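\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\A}{\mathfrak A}
\newcommand{\D}{\mathfrak D}
\newcommand{\M}{\mathcal M}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Alg}{\operatorname{Alg}}
\begin{document}
\title{Kuiper type theorems for subdiagonal algebras and nest algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\A$ be a type 1 subdiagonal algebra with diagonal $\D$ in a finite von Neumann algebra $\M$. We prove that the invertible group of $\A$ is norm connected if and only if $\D$ contains the center of $\M$, and that it is then homotopy equivalent to the invertible group of $\D$. In contrast with $H^\infty(\mathbb T)$, this is always the case in a factor. The same homotopy equivalence holds for every nest subalgebra of $\M$ and for every finite subdiagonal algebra with an irreducible diagonal of type II$_1$. We also determine the homotopy type of the invertible group of every nest algebra on a separable Hilbert space.\\
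{\bf keywords} von Neumann algebra, subdiagonal algebra, nest algebra, invertible group, factorization, homotopy type
\end{abstract}
\maketitle

\section{Introduction}

By Kuiper's theorem \cite{kui}, the invertible operators on an infinite dimensional Hilbert space form a contractible group in the norm topology. Algebras of analytic operators can behave quite differently. The invertible group of $H^\infty(\mathbb T)$ is not even connected, because the conjugate of a bounded function may be unbounded. Arveson's subdiagonal algebras \cite{arv} include both $H^\infty(\mathbb T)$ and the triangular matrices. Ji \cite{ji} singled out those for which Beurling's theorem holds, the type 1 subdiagonal algebras, and proved that they have the universal factorization property. Thus their invertible elements, modulo the unitaries of the diagonal, parametrize the positive invertible operators. This parametrization is not a homeomorphism in general, and it leaves the topology of the invertible group undetermined.

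The literature on this topology concerns connectedness. For nest algebras the question goes back to the 1970s (cf.\ \cite{zy}). Pitts \cite{pit} disposed of a proposed counterexample, Davidson and Orr \cite{do} proved connectedness for nests of infinite multiplicity, and Davidson, Orr and Pitts \cite{dop} did so for nests without isolated atoms of finite multiplicity. For finite subdiagonal algebras, Marsalli and West \cite{mw} proved connectedness in the strong topology, which does not distinguish $H^\infty(\mathbb T)$ from its noncommutative relatives. We are concerned with the norm topology and with the whole homotopy type. We begin with some notions.

Throughout, $\M$ is a von Neumann algebra with a faithful normal tracial state $\tau$ and center $Z(\M)$, and $\Phi$ is the $\tau$-preserving conditional expectation onto a von Neumann subalgebra $\D$. A $\sigma$-weakly closed subalgebra $\A$ is a \emph{finite subdiagonal algebra} with diagonal $\D$ if $\A\cap\A^*=\D$, $\Phi$ is multiplicative on $\A$, and $\A+\A^*$ is $\sigma$-weakly dense in $\M$. We call the diagonal \emph{irreducible} if $\D'\cap\M\subseteq\D$. Put $\A_0=\A\cap\ker\Phi$, and let $H^2$, $H^2_0$ be the closures of $\A$, $\A_0$ in $L^2(\M)$. Then $L^2(\M)=H^2\oplus(H_0^2)^*$, and $\A=H^2\cap\M$ by Exel's theorem \cite{exe}. We write $\A^{-1}$ for the invertible group of $\A$. By \cite[Theorem 4.2.1]{arv}, each positive invertible $X\in\M$ equals $A^*A$ for a unique $A\in\A^{-1}$ with $\Phi(A)\geq0$. We call $A$ the \emph{outer factor} of $X$.

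Put
$$G(\A)=\{A\in\A^{-1}:\Phi(A)=I\},\qquad r(A)=\Phi(A)^{-1}A .$$
The map $r$ retracts $\A^{-1}$ onto $G(\A)$, and $(\Phi,r)$ is a homeomorphism of $\A^{-1}$ onto $\D^{-1}\times G(\A)$. So if $G(\A)$ is contractible, then $\Phi:\A^{-1}\to\D^{-1}$ is a homotopy equivalence and $\A^{-1}$ is connected. As $G(\A)$ is open in the affine Banach space $I+\A_0$, it is contractible as soon as every continuous map into it from the boundary $\partial\Delta$ of a simplex extends to $\Delta$ (\cite{pal}).

The algebra $\A$ is of \emph{type 1} if every right invariant subspace $\mathfrak M\subseteq H^2$ is generated by its wandering subspace $\mathfrak M\ominus[\mathfrak M\A_0]_2$ (\cite[Definition 2.1]{ji}). The basic examples are the non-self-adjoint crossed products of \cite{mms}.

Our main result, Theorem 5.3, says that for a type 1 subdiagonal algebra
$$\A^{-1}\text{ is connected}\iff G(\A)\text{ is contractible}\iff Z(\M)\subseteq\D .$$
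In Section 2 we join almost unitary elements to $I$ in triangular matrix algebras and in certain ultraproducts, using theorems of Marcus, Spielman and Srivastava \cite{mss} and of Popa \cite{pop}. (Paving was related to triangular factorization earlier in \cite{pr}.) In Section 3 we pass to all homotopy groups by applying Bott periodicity to an auxiliary $C^*$-algebra. Norm paving fails over maximal abelian subalgebras of separable II$_1$ factors \cite{pv}, so these arguments do not apply directly to crossed products. In Section 4 we overcome this by showing that contractibility descends from the tracial ultrapowers of $\A$ to $\A$. Even for the connectedness of $\A^{-1}$, this step uses the fundamental group in the ultrapower. It yields contractibility for irreducible diagonals of type II$_1$ and for all nest subalgebras of $\M$. Section 5 treats type 1 subdiagonal algebras. In Section 6 we show that the invertible group of any nest algebra on a separable Hilbert space is homotopy equivalent to that of its atomic diagonal.

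\section{Almost unitary elements of a finite subdiagonal algebra}

For $A\in\A^{-1}$ and $X\in\M$ put
$$d(A)=\log\max\{\|A\|,\|A^{-1}\|\},\qquad c(X)=\|\Phi(X^*X)\|^{1/2}.$$
Then $d(AB)\leq d(A)+d(B)$ and $d(\Phi(A))\leq d(A)$, so $d(r(A))\leq2d(A)$. The seminorm $c$ satisfies $c(YXU)\leq\|Y\|c(X)$ for $Y\in\M$ and unitary $U\in\D$. Expanding the products gives
\begin{equation}\label{small}
c(A-I)^2,\ c(A^*-I)^2\ \leq\ e^{2d(A)}-1+2\|\Phi(A)-I\| .
\end{equation}
An \emph{$(L,\eta)$-path} is an $L$-Lipschitz map $[0,1]\to G(\A)$ along which $d\leq L\eta$. We say that $A$ is \emph{supported on} a projection $R\in\D$ if $A-I=R(A-I)R$.

\medskip
{\bf Definition 2.1.} We consider the following properties of $\A$.

(P) For each $\varepsilon>0$ there is $m$ such that for every self-adjoint $X\in\ker\Phi$ there are unitaries $W_1,\dots,W_m\in\D$ with $\|\frac1m\sum_aW_aXW_a^*\|\leq\varepsilon\|X\|$.

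(S) There is $\kappa$ such that for every contraction $X\in\M$ there is a self-adjoint unitary $V\in\D$ with $\|XVX^*\|\leq\kappa\,c(X)$.

(C) There are $L,\eta_0>0$ such that every $A\in G(\A)$ with $d(A)\leq\eta\leq\eta_0$ is joined to $I$ by an $(L,\eta)$-path.
\medskip

If $X,Y$ are contractions with $c(X),c(Y)\leq\delta$, then (S) applied to $(\frac12X^*X+\frac12Y^*Y)^{1/2}$ gives $V$ with $\|XVY^*\|\leq2\kappa\delta$.

\medskip
{\bf Lemma 2.2.} Assume (P) and (S), and let $\theta>0$. There are $L,\eta_0>0$, depending only on $\theta$ and the constants in (P) and (S), such that every $A\in G(\A)$ with $d(A)\leq\eta\leq\eta_0$ is joined by an $(L,\eta)$-path to some $A'$ with $d(A')\leq\theta\eta$.

\begin{proof}
Fix $\varepsilon>0$ and $p\in\mathbb N$ with $6\varepsilon+26p^{-1/2}\leq\theta/2$. Take $m$ from (P) and put $k=mp$. Implied constants may depend on $k$ and $\kappa$, and $\eta$ is small in terms of these.

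Put $\tilde A=A\Phi(A^*A)^{-1/2}$. Then $\tilde A^*\tilde A=I+X$ with $\Phi(X)=0$ and $\|X\|\leq5\eta$. Choose $W_a$ so that $Y=\frac1m\sum_aW_aXW_a^*$ has norm at most $5\varepsilon\eta$. Let $A_j$ be the outer factor of $I+\frac jkX$ and put $B_j=A_jA_{j-1}^{-1}$. Then
$$\tilde A=B_k\cdots B_1,\qquad B_j^*B_j-I=\tfrac1k(A_{j-1}^{-1})^*XA_{j-1}^{-1}.$$
Any product $R$ of boundedly many conjugates of the $A_j^{\pm1}$ by unitaries of $\D$ has $d(R)+\|\Phi(R)-I\|=O(\eta)$. Hence $c(R-I)$ and $c(R^*-I)$ are $O(\eta^{1/2})$ by (\ref{small}).

For $1\leq i\leq p$ put $C_i=(W_mB_{im}W_m^*)\cdots(W_1B_{(i-1)m+1}W_1^*)$. Telescoping gives
$$C_i^*C_i-I=\frac1k\sum_{a=1}^mR_{ia}^*(W_aXW_a^*)R_{ia},$$
where $R_{ia}$ is $W_aA_{(i-1)m+a-1}^{-1}W_a^*$ times the product of the $a-1$ rightmost factors of $C_i$. For self-adjoint $X'$ we have $R^*X'R-X'=Z+Z^*$ with $Z=\frac12(R^*+I)X'(R-I)$. Therefore
$$C_i^*C_i-I=\tfrac1p(Y+Z_i+Z_i^*),\qquad\|Z_i\|\leq11\eta,\quad c(Z_i)=O(\eta^{3/2}).$$

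We now choose self-adjoint unitaries $V_1,\dots,V_p\in\D$ in turn. Put $F_0=I$, $S_0=0$ and
$$F_i=V_iC_iV_iF_{i-1},\qquad T_i=F_{i-1}^*V_iZ_iV_iF_{i-1},\qquad S_i=S_{i-1}+T_i .$$
For any choices, $\|T_i\|\leq12\eta$. Writing $F_{i-1}=I+(F_{i-1}-I)$, we see that $c(T_i)$ and $c(S_{i-1}F_{i-1}^*)$ are $O(\eta^{3/2})$. By (S) we may choose $V_i$ so that $\|Z_iV_i(S_{i-1}F_{i-1}^*)^*\|=O(\eta^{5/2})$. Then $\|T_iS_{i-1}^*\|=O(\eta^{5/2})$, and
$$\|S_i\|^2=\|S_iS_i^*\|\leq\|S_{i-1}\|^2+144\eta^2+O(\eta^{5/2}).$$
Thus $\|S_p\|\leq13p^{1/2}\eta$. Telescoping again,
$$\|F_p^*F_p-I\|=\frac1p\Big\|\sum_iF_{i-1}^*V_iYV_iF_{i-1}+S_p+S_p^*\Big\|\leq(6\varepsilon+26p^{-1/2})\eta .$$
So $A'=r(F_p)$ has $d(A')\leq\theta\eta$.

Join $A$ to $\tilde A$ through $A\Phi(A^*A)^{-t/2}$. Join $\tilde A$ to $F_p$ by moving from $I$ to each $W_a$ and $V_i$ along one-parameter unitary groups in $\D$ with generators of norm at most $\pi$. Applying $r$ gives the required path.
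\end{proof}

{\bf Lemma 2.3.} There are absolute constants $L,\eta_0>0$ with the following property. Let $A\in G(\A)$ with $d(A)\leq\eta\leq\eta_0$, and let $P\in\D$ be a projection with $\|P(A-I)\|\leq3/2$. Then $A$ is joined by an $(L,\eta)$-path to an element $A'$ supported on $I-P$ with $d(A')\leq20\eta$.

\begin{proof}
Put $N=A-I$ and, for $0\leq t\leq1$,
$$D_t=I-P+tP,\qquad R_t=\big(I+\tfrac12(I-D_t^2)N\big)^{-1},\qquad A_t=I+D_tNR_tD_t .$$
By the Neumann series, $R_t\in\A$ and $\|R_t\|\leq4$. So $A_t$ is a Lipschitz path in $I+\A_0$, $A_1=A$, and $A_0$ is supported on $I-P$. Moreover,
\begin{align*}
A_t^*A_t-I&=D_tR_t^*\big(N+N^*+N^*(I-D_t^2)N+N^*D_t^2N\big)R_tD_t\\
&=D_tR_t^*(A^*A-I)R_tD_t .
\end{align*}
This has norm at most $16(e^{2\eta}-1)$. Since $\M$ is finite, $A_t$ is invertible in $\M$, and $\|A_t^{\pm1}\|\leq e^{20\eta}$ for small $\eta$. The set of $t$ with $A_t^{-1}\in\A$ is open and closed and contains $1$.
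\end{proof}

Given finite subdiagonal algebras $\A_\nu\subseteq\M_\nu$ and a free ultrafilter $\omega$ on $\mathbb N$, let $\prod_\omega\A_\nu$ be the set of elements of the tracial ultraproduct $\prod_\omega\M_\nu$ represented by bounded sequences $X_\nu\in\A_\nu$. We write $\A^\omega$ for the ultrapower.

\medskip
{\bf Lemma 2.4.} $\A=\prod_\omega\A_\nu$ is a finite subdiagonal algebra with diagonal $\prod_\omega\D_\nu$. If the $\A_\nu$ have (S) and (C) with common constants, then $\A$ has (S) and (C).

\begin{proof}
Let $(X_\nu)$ represent a contraction in $\A$, and let $B_\nu$ be the outer factor of $\max(1,X_\nu^*X_\nu)$. Then $\Phi(B_\nu)\geq I$, so $\|B_\nu-I\|_2^2\leq\tau(B_\nu^*B_\nu)-1\to0$ along $\omega$. Hence the contractions $X_\nu B_\nu^{-1}$ represent the same element. The unit ball of $\A$ is thus the metric ultraproduct of the unit balls. It is therefore $\|\cdot\|_2$-complete, and $\A$ is $\sigma$-weakly closed. The expectation onto $\prod_\omega\D_\nu$ is multiplicative on $\A$, and coordinatewise factorization writes every positive invertible element as $A^*A$ with $A\in\A^{-1}$. By \cite[Theorem 1.1]{bl1}, such an algebra is subdiagonal.

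If $A\in G(\A)$, lift $A^*A$ with the same spectral bounds and take outer factors $A_\nu$. By uniqueness, $(r(A_\nu))$ represents $A$, and $d(r(A_\nu))\leq2d(A)$. This gives (C). If $X\neq0$ is a contraction, lift it to contractions $X_\nu$ and multiply these on the right by the spectral projections of $\Phi(X_\nu^*X_\nu)$ for $[0,4c(X)^2]$. We obtain a lift with $c(X_\nu)\leq2c(X)$, which gives (S).
\end{proof}

Let $\mathcal T_n$ be the algebra of upper triangular $n\times n$ matrices. We use three classes of finite subdiagonal algebras:

(a) countable $\ell^\infty$-direct sums of algebras $L^\infty(Y)\otimes\mathcal T_n$;

(b) ultraproducts of algebras of class (a);

(c) ultraproducts of algebras with irreducible diagonals of type II$_1$.

\noindent Class (c) is closed under compression by nonzero projections of the diagonal.

\medskip
{\bf Lemma 2.5.} The algebras $\mathcal T_n$ and those of class (c) have (P) and (S) with absolute constants. Moreover, for each contraction $X\in\M$ there is a projection $P\in\D$ with
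\begin{equation}\label{half}
2XPX^*\leq XX^*+5c(X)I
\end{equation}
which can be chosen as follows. For $\mathcal T_n$ with the indices partitioned into pairs, $P$ selects one index from each pair. In class (c), $P$ has center-valued trace $\frac12$ in $\D$.

\begin{proof}
For $\mathcal T_n$, (P) is the paving theorem of \cite{mss}, since compression to $m$ diagonal blocks is an average of $m$ conjugations by diagonal unitaries. The main theorem of \cite{mss} states that if independent, finitely supported random vectors $v_i$ satisfy $\sum\mathbb Ev_iv_i^*=I$ and $\mathbb E\|v_i\|^2\leq\varepsilon$, then $\sum v_iv_i^*\leq(1+\sqrt\varepsilon)^2I$ with positive probability. If only $S=\sum\mathbb Ev_iv_i^*\leq I$, we add short constant vectors and obtain $\sum v_iv_i^*\leq S+(2\sqrt\varepsilon+\varepsilon)I$.

Let $x_i$ be the columns of $X$ and $\varepsilon=2c(X)^2$. Letting $v_i$ be $\sqrt2x_i\oplus0$ or $0\oplus\sqrt2x_i$ with equal probability, we get (\ref{half}) for both $P$ and $I-P$. This is (S) with $V=2P-I$. Taking instead one vector $\sqrt2x_i$ at random from each pair gives the last assertion.

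Now let $\A$ be of class (c). Embed $\M_\nu$ in the II$_1$ factor $\M_\nu*L(\mathbb Z)$. As $\D_\nu$ is diffuse, its relative commutant is still $Z(\D_\nu)$. So the relative commutant of $\D$ in the ultraproduct of these factors is $Z(\D)$. Let $E$ be the expectation onto it. No corner of $\D_\nu$ embeds in the abelian algebra $Z(\D_\nu)$, so Popa's theorem \cite[Theorem 0.1]{pop} applies. It gives, for any $\|\cdot\|_2$-separable subspace $\mathcal X\subseteq\ker E$, a diffuse abelian von Neumann algebra $\mathcal C\subseteq\D$ such that
$$E(x_0a_1x_1\cdots a_nx_n)=0$$
whenever $n\geq1$, the $a_i\in\mathcal C$ have trace zero, $x_1,\dots,x_{n-1}\in\mathcal X$ and $x_0,x_n\in\mathcal X\cup\{I\}$.

Given $X$, take a separable $E$-invariant von Neumann algebra $\mathcal B\ni X$ and $\mathcal X=\mathcal B\cap\ker E$. Then $\mathcal B$ and $\mathcal C\vee E(\mathcal B)$ are free over $E(\mathcal B)$. On $L^2(\mathcal B\vee\mathcal C)$ let $Q$ project onto the closed span of the reduced words beginning with a letter from $\mathcal C$. Then
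$$QYQ=E(Y)Q\quad(Y\in\mathcal B),\qquad Q^\perp aQ^\perp=0\quad(a\in\mathcal C,\ \tau(a)=0).$$
Let $V\in\mathcal C$ be a self-adjoint unitary of trace zero. Then $E(V)=0$, $V=QV+Q^\perp VQ$ and $\|XQ\|\leq c(X)$. So $\|XVX^*\|\leq2c(X)$, which proves (S), and (\ref{half}) with $P=\frac12(I+V)$.

For (P) we use Powers' averaging argument. If $\Phi(X)=0$, then $X=Q^\perp X+QXQ^\perp$. For a Haar unitary $W\in\mathcal C$ the projections $W^aQ^\perp W^{-a}$ are orthogonal. Hence $\|\sum_{a=1}^mW^aXW^{-a}\|\leq2\sqrt m\|X\|$.
\end{proof}

The next proof uses a sequence of shrinking corners, as Fack and de la Harpe \cite{fh} did for commutators.

\medskip
{\bf Theorem 2.6.} The algebras of classes (a), (b) and (c) have (S) and (C).

\begin{proof}
It suffices to prove (C), with absolute constants, for class (c) and for $\mathcal T_n$ with $n=2^l$. Other $n$ follow by compression to an initial corner, class (a) follows by norm approximation with simple functions, and class (b) by Lemma 2.4.

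We choose orthogonal projections $P_0,P_1,\ldots\in\D$. In class (c), let $P_j$ have center-valued trace $2^{-j-1}$ in $\D$. In $\mathcal T_n$, let $P_j$ $(j<l)$ correspond to the odd multiples of $2^j$. Put $P_{-1}=I$. We claim that for small $\eta$, every $A\in G(\A)$ supported on $P_j$ with $d(A)\leq\eta$ is joined to some $A'$ supported on $P_{j+1}$ with $d(A')\leq\eta$, by an $(L,\eta)$-path supported on $P_j\vee P_{j+1}$.

In $\mathcal T_n$ we pair consecutive indices of $P_j$. Each pair spans an interval containing exactly one index of $P_{j+1}$. In both cases apply (\ref{half}) in the corner given by $P_j$ to $X=\frac13(A-I)^*$. By (\ref{small}) we get $\|P(A-I)\|^2\leq2+O(\eta^{1/2})\leq9/4$. Lemma 2.3 joins $A$ to an element $B$ supported on $P_j-P$ with $d(B)\leq20\eta$.

Next we move the support to $P_{j+1}$ by a path of unitary conjugations, which does not change $d$. In class (c) this is possible because $P_j-P$ and $P_{j+1}$ are equivalent in $\D$. In $\mathcal T_n$ we rotate each basis vector of $P_j-P$ to the basis vector of $P_{j+1}$ in the same interval. These intervals are disjoint and $B-I$ has zero diagonal, so the conjugates stay in $G(\mathcal T_n)$. Finally we apply Lemma 2.2 with $\theta=1/20$ in the corner given by $P_{j+1}$. This proves the claim.

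Starting from $A_{-1}=A$, we obtain $A_j$ supported on $P_j$ and paths $g_j$ from $A_j$ to $A_{j+1}$. In $\mathcal T_n$ the process ends with $A_{l-1}=I$, since $P_{l-1}$ has rank one. For $j\geq0$ the path $h_j(t)=g_j(t)A_{j+1}^{-1}$ is supported on $P_j+P_{j+1}$ and goes from $A_jA_{j+1}^{-1}$ to $I$. Each of the two products in
$$\Big(\prod_{j\text{ even}}h_j(t)\Big)\Big(\prod_{j\text{ odd}}h_j(t)\Big)$$
is a direct sum. So this is an $(L',\eta)$-path from $A_0$ to $I$ with an absolute constant $L'$. Preceding it by $g_{-1}$ proves (C).
\end{proof}

\section{Higher homotopy groups}

We need a lifting lemma and a lemma on idempotents. The latter is a wandering vector argument as in \cite{bl2}.

\medskip
{\bf Lemma 3.1.} Let $q:\mathcal E\to\mathcal F$ be a bounded linear surjection of Banach spaces and $\Delta$ a convex polytope. If $f:\partial\Delta\to\mathcal E$ is continuous, then every continuous extension of $qf$ to $\Delta$ lifts to a continuous extension of $f$.

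\begin{proof}
Take any continuous lift, by the Bartle--Graves theorem. On $\partial\Delta$ it differs from $f$ by a map into $\ker q$. Extend this map radially and subtract it.
\end{proof}

{\bf Lemma 3.2.} Let $e\in\A$ be an idempotent such that $p=\Phi(e)$ is a projection. There is $V\in\A$ such that $V^*V=p$, $VV^*$ is the range projection of $e$, $V^*e\in\A$ and $\Phi(V)\geq0$.

\begin{proof}
Let $\xi$ be the orthogonal projection of $e$ onto $eH^2\ominus eH_0^2$. Then $e\xi=\xi$ and $\Phi(\xi)=p$. Since $\tau(\xi^*eX)=0$ for $X\in\A_0$, we have $\xi^*e\in H^2$. So the self-adjoint element $\xi^*\xi=(\xi^*e)\xi$ annihilates $\A_0+\A_0^*$, and
$$\xi^*\xi=\Phi(\xi^*\xi)=\Phi(\xi^*e)p,\qquad\Phi(\xi^*\xi)\geq\Phi(\xi)^*\Phi(\xi)=p .$$
Hence $|\xi|$ has a bounded inverse $D\in p\D p$. Put $V=\xi D$. Then $V^*V=p$, $eV=V$ and $\Phi(V)=D$. Both $V$ and $V^*e$ lie in $H^2\cap\M=\A$. The range projection of $e$ dominates $VV^*$ and has trace $\tau(e)=\tau(p)$, so it equals $VV^*$.
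\end{proof}

Let $\mathcal E$ be the Banach algebra of bounded sequences $(X_\nu)$ in $\A$ with $\|\Phi(X_\nu)\|\to0$. Its image $\mathcal J$ in $\ell^\infty(\M)/c_0(\M)$ is a closed subalgebra, so
$$\mathcal Q=\mathcal J\cap\mathcal J^*$$
is a $C^*$-algebra. Let $\mathcal U_n$ be the group of unitaries in $I+M_n(\mathcal Q)$. On $\A^{-1}$ we use the pseudometric
$$\rho(A,B)=d(AB^{-1})+\|\Phi(A)-\Phi(B)\| .$$
A sequence $(A_\nu)\in I+\mathcal E$ represents an element of $\mathcal U_1$ if and only if $A_\nu\in\A^{-1}$ for large $\nu$ and $\rho(A_\nu,I)\to0$. Indeed, the adjoint of such an element is its inverse, and it also has a representative in $I+\mathcal E$. By perturbation, the two conditions hold uniformly on any compact set of such sequences.

\medskip
{\bf Proposition 3.3.} If $\A$ has (S) and (C), then $\pi_k(\mathcal U_1)=0$ for all $k\geq0$.

\begin{proof}
We first show that $\mathcal U_n\subseteq\mathcal U_{2n}$ is a weak homotopy equivalence. The argument is related to the stability criterion of \cite{hr}. The entries of $u-I$, for $u$ in a compact subset of $\mathcal U_{2n}$, lie in a separable $C^*$-algebra $\mathcal B\subseteq\mathcal Q$. Let $h=(h_\nu)$ be a strictly positive element of $\mathcal B$. Since $h^*h\in\mathcal J$, we have $c(h_\nu)\to0$. By (S) there is a self-adjoint unitary $v=(V_\nu)$ with $V_\nu\in\D$ and $hvh=0$. Then $v$ multiplies $\mathcal Q$ into itself, and $\mathcal Bv\mathcal B=0$. With $n\times n$ blocks put
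$$s_t=\begin{pmatrix}1&v\sin t\\0&\cos t\end{pmatrix},\qquad0\leq t\leq\pi/2 .$$
We have $as_t^*s_tb=ab$ for $a,b\in M_{2n}(\mathcal B)$, so $a\mapsto s_tas_t^*$ is a $*$-homomorphism into $M_{2n}(\mathcal Q)$. Thus $u\mapsto I+s_t(u-I)s_t^*$ deforms the compact set into $\mathcal U_n$, fixing its points in $\mathcal U_n$. This proves the assertion.

By Bott periodicity \cite{bla}, $\pi_k(\mathcal U_1)$ is therefore $K_1(\mathcal Q)$ for even $k$ and $K_0(\mathcal Q)$ for odd $k$. Applying (C) in each coordinate shows that $\mathcal U_1$ is connected. Hence $K_1(\mathcal Q)=0$.

An element of $K_0(\mathcal Q)$ has the form $[q]-[p]$, where $p$ is a scalar projection and $q\in p+M_n(\mathcal Q)$ is a projection. By the Riesz functional calculus, $q$ is represented by idempotents $e_\nu\in p+M_n(\A_0)$, and $\|e_\nu-e_\nu^*\|\to0$. Take $V_\nu$ from Lemma 3.2 for $M_n(\A)$. As $V_\nu^*=V_\nu^*e_\nu^*$, we have $\|V_\nu^*-V_\nu^*e_\nu\|\to0$. Since $\Phi(V_\nu^*e_\nu)\Phi(V_\nu)=p$ and $\Phi(V_\nu)\geq0$, it follows that $\Phi(V_\nu)\to p$. So $(V_\nu)$ defines $V\in p+M_n(\mathcal Q)$ with $V^*V=p$ and $VV^*=q$. Hence $K_0(\mathcal Q)=0$.
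\end{proof}

We now induct over skeleta, as in Smale's Vietoris theorem \cite{sma}.

\medskip
{\bf Theorem 3.4.} If $\A$ has (S) and (C), then $G(\A)$ is contractible. In particular this holds in classes (a), (b) and (c).

\begin{proof}
Let $f:\partial\Delta\to G(\A)$ be continuous. Because of the retraction $r$, it is enough to extend $f$ to a continuous map $\Delta\to\A^{-1}$. Extend $f^*f$ to a continuous map $X$ from $\Delta$ into the positive invertible elements, and let $F(x)$ be the outer factor of $X(x)$. Then $F$ extends $f$, and $F^{\pm1}$ are bounded. We have $d(F(x)F(y)^{-1})=d(X(x)^{1/2}X(y)^{-1/2})$. If this number is $\delta$, then
$$e^{-2\delta}\Phi(F(y))^2\leq\Phi(F(x))^2\leq e^{2\delta}\Phi(F(y))^2 .$$
So $F$ is uniformly continuous for $\rho$, although it need not be norm continuous.

Take triangulations $\Delta_\nu$ of $\Delta$ with mesh tending to $0$. We regard each $j$-simplex $\sigma$ as an affine map on the standard $j$-simplex. By induction on $j$ we construct, for all large $\nu$, continuous extensions $f_\nu$ of $f$ to the union of $\partial\Delta$ and the $j$-skeleton of $\Delta_\nu$, with values in $\A^{-1}$, such that

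(i) $\sup_x\rho(f_\nu(x),F(x))\to0$;

(ii) the maps $f_\nu\circ\sigma$, for all $\nu$ and all $j$-simplices $\sigma$ of $\Delta_\nu$, are equicontinuous in norm.

For $j=0$ take $f_\nu=F$ at the vertices. For the inductive step, list in one sequence the $(j+1)$-simplices of all the $\Delta_\nu$ that do not lie in $\partial\Delta$, and pick a point $x_\sigma$ in each. On the boundary of the standard $(j+1)$-simplex put
$$g_\sigma=(f_\nu\circ\sigma)F(x_\sigma)^{-1}.$$
This sequence is equicontinuous, and $\rho(g_\sigma,I)\to0$ uniformly. It is thus a continuous map into $I+\mathcal E$ lying over a map into $\mathcal U_1$. By Proposition 3.3 and Lemma 3.1, it extends to a map of the same kind on the whole standard simplex. All but finitely many of the extended $g_\sigma$ take values in $\A^{-1}$. Defining $f_\nu\circ\sigma=g_\sigma F(x_\sigma)$, we obtain (i) and (ii). For simplices in $\partial\Delta$, (ii) follows from the uniform continuity of $f$.

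When $j=\dim\Delta$, any one $f_\nu$ is the desired extension.
\end{proof}

\section{Analytic partitions of unity and tracial ultrapowers}

We next remove errors that are small only in $\|\cdot\|_2$. The tool is an almost central partition of unity that almost lies in $\A$. Analytic partitions of unity on the circle are due to Bourgain \cite{bou}. The majorant below comes from the iteration of Rubio de Francia, as used for Hardy spaces in \cite{kis}.

For self-adjoint $y\in L^2(\M)$, let $\tilde y$ be the self-adjoint element with $y+i\tilde y\in H^2$ and $\Phi(\tilde y)=0$. Then $\|\tilde y\|_2\leq\|y\|_2$. If $y\geq0$ and $t>0$, then
\begin{equation}\label{res}
(t+y+i\tilde y)^{-1}\in\A .
\end{equation}
For bounded $y$ this is in \cite{ran}. The general case follows by truncating $y$, since these inverses have norm at most $1/t$ and converge in $L^2$ by the resolvent identity.

\medskip
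{\bf Lemma 4.1.} Given $n\in\mathbb N$ and $\varepsilon_j>0$ $(j\geq1)$, there are $\delta_j>0$ with the following property. Let each $\mathcal F_j\subseteq\M$ consist of at most $n$ contractions, and let $a_j\in\M$ be positive with $\|a_j\|_2\leq\delta_j$. Then there are positive $e_j\in\M$ such that $\sum e_j^2=I$, $e_ie_j=0$ for $|i-j|>1$, and
$$\dist(e_j,\A)<\varepsilon_j,\qquad\|[e_j,Y]\|\leq\varepsilon_j\ \ (Y\in\mathcal F_j),\qquad\|e_ja_je_j\|\leq\varepsilon_j^2 .$$

\begin{proof}
In a finite von Neumann algebra every contraction is the mean of two unitaries. Increasing $n$, we may thus assume that each $\mathcal F_j$ is a set of unitaries closed under adjoints. Let $T_j>0$ satisfy $T_{j+1}\geq2T_j$. These numbers will be chosen in terms of $n$ and $(\varepsilon_j)$ only. Put $\delta_j=2^{-j}\varepsilon_j^2e^{-2T_j}$, so that
$$a=I+\sum_j\varepsilon_j^{-2}e^{2T_j}a_j\in L^2(\M).$$
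For positive $y\in L^2(\M)$ define
$$\Gamma(y)=|\tilde y|+\sum_j\frac1{2^jn}\sum_{U\in\mathcal F_j}UyU^*.$$
Then $\|\Gamma(y)\|_2\leq2\|y\|_2$. Hence $w=\sum_{k\geq0}4^{-k}\Gamma^k(a)$ converges in $L^2(\M)$, and
$$w\geq a,\qquad\pm\tilde w\leq4w,\qquad UwU^*\leq2^{j+2}n\,w\quad(U\in\mathcal F_j).$$

For $T>0$ consider the operator monotone decreasing function
$$\varphi_T(\lambda)=\frac1T\int_{e^T}^{e^{2T}}\frac{dt}{t+\lambda}=\frac1T\log\frac{e^{2T}+\lambda}{e^T+\lambda}.$$
For $C\geq1$ we have $\varphi_T(C\lambda)\geq\varphi_T(\lambda)-T^{-1}\log C$. Using this for $U$ and for $U^*$, we get
\begin{equation}\label{comm}
\|[\varphi_T(w),U]\|\leq T^{-1}\log(2^{j+2}n)\qquad(U\in\mathcal F_j).
\end{equation}

We compute in the algebra of operators affiliated with $\M$. Write $\tilde w=w^{1/2}bw^{1/2}$ with $b=b^*$ and $\|b\|\leq4$. Put $s_t=w^{1/2}(t+w)^{-1/2}$ and $z_t=is_tbs_t$. Then
$$t+w+i\tilde w=(t+w)^{1/2}(I+z_t)(t+w)^{1/2},\qquad\|(I+z_t)^{-1}\|\leq1.$$
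Since $(I+z_t)^{-1}-I=-z_t+z_t(I+z_t)^{-1}z_t$, we obtain
$$(t+w+i\tilde w)^{-1}-(t+w)^{-1}=u_tm_tu_t,\qquad u_t=w^{1/2}(t+w)^{-1},\quad\|m_t\|\leq20 .$$
Now $\int_0^\infty u_t^2\,dt=I$. So the Cauchy--Schwarz inequality and (\ref{res}) give
\begin{equation}\label{near}
\dist(\varphi_T(w),\A)\leq20/T .
\end{equation}

Let $\psi_j(\lambda)$ equal $1$ for $\log\lambda\leq T_j$ and $0$ for $\log\lambda\geq2T_j$, and be linear in $\log\lambda$ in between. Then $|\psi_j-\varphi_{T_j}|\leq1/T_j$. Put $\psi_0=0$ and $e_j=(\psi_j(w)-\psi_{j-1}(w))^{1/2}$. The $e_j$ have the stated sum and orthogonality, and
$$e_ja_je_j\leq\varepsilon_j^2e^{-2T_j}e_jwe_j\leq\varepsilon_j^2I .$$
By (\ref{comm}) and (\ref{near}), we can make $\dist(e_j^2,\A)$ and $\|[e_j^2,U]\|$ $(U\in\mathcal F_j)$ smaller than any prescribed numbers by taking the $T_j$ large. Uniform approximation of the square root by polynomials gives the estimates for $e_j$.
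\end{proof}

{\bf Theorem 4.2.} Let $\A$ be a finite subdiagonal algebra. If $G(\A^\omega)$ is contractible for every free ultrafilter $\omega$ on $\mathbb N$, then $G(\A)$ is contractible.

\begin{proof}
Let $f:\partial\Delta\to G(\A)$ be continuous. We first construct a slowly varying sequence of approximate extensions. Extend $f$ in $G(\A^\omega)$ and apply Lemma 3.1. We get a bounded equicontinuous sequence of extensions $f_\nu:\Delta\to I+\A_0$ whose class takes values in $G(\A^\omega)$.

Now use the ultrafilter $\omega\otimes\omega$ on $\mathbb N\times\mathbb N$. On the boundary of $\Delta\times[0,1]$ consider the maps equal to $f_\mu$ on the bottom, $f_\nu$ on the top and $f$ on the sides. Their class takes values in $G(\A^{\omega\otimes\omega})$. Extend it, and lift the extension and its inverse. We obtain bounded equicontinuous families $H_{\mu\nu},H'_{\mu\nu}:\Delta\times[0,1]\to I+\A_0$ such that $H_{\mu\nu}$ has the given boundary values and
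$$\lim_{\mu\to\omega}\lim_{\nu\to\omega}\beta(\mu,\nu)=0,\qquad\text{where }\beta(\mu,\nu)=\sup\|H'_{\mu\nu}H_{\mu\nu}-I\|_2 .$$
Let $K\geq1$ bound these families and $f^{-1}$, and put $\theta=1/(10K)$. Given any $\alpha_i>0$, we can choose $\nu_i$ inductively with $\lim_{\nu\to\omega}\beta(\nu_i,\nu)<\alpha_i$ and $\beta(\nu_{i-1},\nu_i)<\alpha_{i-1}$. Concatenate the homotopies $H_{\nu_i\nu_{i+1}}$ and sample them at a fixed small step. This gives maps $F_j,Y_j:\Delta\to I+\A_0$, bounded by $K$, with
$$F_j|_{\partial\Delta}=f,\qquad\|F_j(x)-F_{j+1}(x)\|\leq\theta,$$
and with $D_j=Y_jF_j-I$ smaller in $\|\cdot\|_2$ than any prescribed positive sequence. The $F_j$ have a common modulus of continuity that does not depend on this sequence.

We may therefore fix in advance a finite set $\Sigma\subseteq\Delta$ such that each $x\in\Delta$ has some $x'\in\Sigma$ with $\|F_j(x)-F_j(x')\|\leq\theta$ for all $j$, and with $x'\in\partial\Delta$ if $x\in\partial\Delta$. Let $\varepsilon=\sum\varepsilon_j$ be small. Taking the $D_j$ small enough, we apply Lemma 4.1 to
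$$\mathcal F_j=\{K^{-1}F_j(x),K^{-1}Y_j(x):x\in\Sigma\},\qquad a_j=\sum_{x\in\Sigma}D_j(x)D_j(x)^*.$$
Put $F=\sum e_jF_je_j$ and $Y=\sum e_jY_je_j$. The map $(X_j)\mapsto\sum e_jX_je_j$ is contractive on $\ell^\infty(\M)$. So $F$ is continuous, $\|F(x)-F(x')\|\leq\theta$ and $\|Y\|\leq K$. At the points of $\Sigma$, with implied constants depending only on $K$,
$$YF=\sum_{|i-j|\leq1}e_iY_ie_ie_jF_je_j=\sum_{|i-j|\leq1}e_i^2\big(I+D_i+Y_i(F_j-F_i)\big)e_j^2+O(\varepsilon).$$
The three terms contribute $I$, $O(\varepsilon)$ and an operator of norm at most $2K\theta$. Hence $\|Y(x')F(x)-I\|\leq3K\theta+O(\varepsilon)$ for all $x\in\Delta$. On $\Sigma\cap\partial\Delta$ we have $F=f+O(\varepsilon)$, so $\|F-f\|\leq2\theta+O(\varepsilon)$ on $\partial\Delta$.

Choose $h_j\in\A$ with $\|h_j-e_j\|\leq\varepsilon_j$, and put $\hat F=I+\sum h_j(F_j-I)h_j$. This is a continuous map into $I+\A_0$ with $\hat F=F+O(\varepsilon)$. Likewise $\dist(Y(x'),\A)=O(\varepsilon)$. For small $\varepsilon$, each $\hat F(x)$ is thus left invertible in $\A$, and hence lies in $G(\A)$ since $\M$ is finite. Finally $\|\hat F-f\|<1/K$ on $\partial\Delta$, so $f$ is linearly homotopic in $G(\A)$ to $\hat F|_{\partial\Delta}$.
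\end{proof}

Theorems 3.4 and 4.2 give the following at once.

\medskip
{\bf Corollary 4.3.} If a finite subdiagonal algebra $\A$ has an irreducible diagonal of type II$_1$, then $G(\A)$ is contractible.
\medskip

By a \emph{block triangular part} of $\A_0$ we mean a subalgebra of $\A_0$ of the form $\sum_{i<j}p_i\mathcal Np_j$, where $\mathcal N\subseteq\M$ is a von Neumann subalgebra and $p_1,\dots,p_l\in\mathcal N$ are projections with sum $I$.

\medskip
{\bf Proposition 4.4.} Suppose there are uniformly bounded linear maps $E_n$ from $\A_0$ into block triangular parts $\mathfrak J_n$ of $\A_0$ such that $\|E_n(X)-X\|_2\to0$ for all $X\in\A_0$. Then $G(\A)$ is contractible.

\begin{proof}
We verify the hypothesis of Theorem 4.2. Let $f:\partial\Delta\to G(\A^\omega)$ be continuous. Choose representatives $(X^i_\nu)_\nu$ in $\A_0$ for a dense sequence in the set of values of $f^{\pm1}-I$. Choose $n(\nu)$ with $\|E_{n(\nu)}(X_\nu^i)-X_\nu^i\|_2<1/\nu$ for $i\leq\nu$. Let $\mathfrak B_\nu=\sum_{i\leq j}p_i\mathcal Np_j$ be the finite subdiagonal algebra with $(\mathfrak B_\nu)_0=\mathfrak J_{n(\nu)}$, and let $\mathfrak B=\prod_\omega\mathfrak B_\nu$. Then $f$ takes values in $G(\mathfrak B)\subseteq G(\A^\omega)$. So it suffices to show that $G(\mathfrak B)$ is contractible.

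Splitting each $\mathcal N$ into its parts of types I and II splits $\mathfrak B$ into two summands. The second is zero or of class (c). So assume that each $\mathcal N$ is of type I. Diagonalizing the $p_i$ in increasing order gives $\mathfrak T_\nu$ of class (a) with $(\mathfrak B_\nu)_0\subseteq(\mathfrak T_\nu)_0$ and $\mathfrak T_\nu\subseteq\mathfrak B_\nu$. Thus $G(\mathfrak B)\subseteq G(\prod_\omega\mathfrak T_\nu)\subseteq\mathfrak B^{-1}$, and $G(\mathfrak B)$ is a retract of a contractible space.
\end{proof}

For a nest $\mathcal L$ of projections in $\M$, the nest subalgebra $\M\cap\Alg\mathcal L$ is a finite subdiagonal algebra with diagonal $\mathcal L'\cap\M$ (\cite[Corollary 3.1.2]{arv}).

\medskip
{\bf Corollary 4.5.} $G(\A)$ is contractible for every nest subalgebra $\A$ of $\M$.

\begin{proof}
Take increasing finite subnests $\mathcal L_n$ with $\|\cdot\|_2$-dense union in $\mathcal L$. The expectations $\Phi_n$ onto $\mathcal L_n'\cap\M$ converge to $\Phi$ pointwise in $\|\cdot\|_2$. Apply Proposition 4.4 with $E_n=\mathrm{id}-\Phi_n$.
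\end{proof}

\section{The invertible group of a type 1 subdiagonal algebra}

Let $\gamma$ be a continuous action of $\mathbb R/2\pi\mathbb Z$ on $\M$, which we call a periodic flow. Put $\M_n=\{X:\gamma_t(X)=e^{int}X\text{ for all }t\}$. After averaging we may assume that $\tau$ is invariant. By Fej\'er's theorem, the $\sigma$-weakly closed span $H^\infty(\gamma)$ of the $\M_n$ with $n\geq0$ is a finite subdiagonal algebra with diagonal $\D=\M_0$.

Every type 1 subdiagonal algebra of $\M$ has this form. Indeed, let $U_i$ be the generating partial isometries of \cite[Theorem 2.5]{ji}. Let $\M_n$ be the $\sigma$-weakly closed span of the sets $U_{i_1}\cdots U_{i_n}\D$, and put $\M_{-n}=\M_n^*$. By \cite[Proposition 2.3 and the proof of Theorem 2.5]{ji}, these spaces have dense span, $\M_m\M_n\subseteq\M_{m+n}$, and $\Phi(\M_n)=0$ for $n\neq0$. In the GNS space of a faithful normal $\Phi$-invariant state, multiplication of $\M_n$ by $e^{int}$ defines a unitary group that implements the required flow. In particular, the existence of a $\Phi$-invariant trace is automatic, as shown in \cite{ji2}.

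\medskip
{\bf Lemma 5.1.} If $Z(\M)\subseteq\D$, then the diagonal of $H^\infty(\gamma)$ is irreducible.

\begin{proof}
Otherwise the $\gamma$-invariant algebra $\D'\cap\M$ contains a nonzero partial isometry $V\in\M_n$ with $n>0$. The projections $V^*V$ and $VV^*$ lie in $\D$. They therefore commute with $V$ and are equal. Compressing by this projection, we may assume that $V$ is unitary.

The fixed point algebra of $\gamma_{2\pi/n}$ is generated by $\D$ and $V$, so $V$ is central in it. The expectation $E$ onto it is an average of $n$ automorphisms, and $X\leq nE(X)$ for $X\geq0$. The spectral projections of $V$ for $n+1$ equal arcs are translates of each other under $\gamma$. Since $\gamma$ fixes $Z(\M)$, they have the same center-valued trace. So they are the diagonal elements of a system of matrix units $e_{ij}$, and $E(e_{ij})=e_{ii}E(e_{ij})e_{jj}=0$ for $i\neq j$. The nonzero projection $P=\frac1{n+1}\sum e_{ij}$ now satisfies $P\leq nE(P)=\frac n{n+1}I$, which is impossible.
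\end{proof}

The next lemma is a form of Rokhlin's lemma.

\medskip
{\bf Lemma 5.2.} If the diagonal of $\A=H^\infty(\gamma)$ is irreducible and of type I, then $\A$ satisfies the hypothesis of Proposition 4.4.

\begin{proof}
Write $Z=Z(\D)$. On each homogeneous summand of $\D$, matrix units show that $Z'\cap\M$ is generated by $\D$ and $\D'\cap\M$. Thus $Z'\cap\M=\D$.

For $n\neq0$, every nonzero projection $z\in Z$ dominates a nonzero projection $z'\in Z$ with $z'\M_nz'=0$. To see this, let $0\neq X\in z\M_nz$. It does not commute with $Z$, so $Y=(z-p)Xp\neq0$ for some projection $p\leq z$ in $Z$. As $\M_nY^*\subseteq\D$ and $Y^*p=0$, we have $p\M_nY^*=0$. Hence the central support $z'\leq p$ of $Y^*Y$ in $\D$ will do.

Fix $k\geq1$ and put $m=k^2$. Let $b\in Z$ be a maximal projection with $b\M_nb=0$ for $0<|n|<m$. Let $b_n\in Z$ be the join of the range projections of the elements of $\M_nb$. Then $b_nb_{n'}=0$ for $0<|n-n'|<m$, and $\bigvee_{|n|<m}b_n=I$ by maximality. For $X\in\M_l$, the inclusions $X\M_n\subseteq\M_{n+l}$ and $X^*\M_{n+l}\subseteq\M_n$ give
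\begin{equation}\label{shift}
Xb_n=b_{n+l}X .
\end{equation}

Regard $Z$ as an algebra of measurable functions. At almost every point the set $\{n:b_n=1\}$ is $m$-separated and meets $(-m,m)$. For $s\in\mathbb Z$ let $N_s\in Z$ be its element nearest to $s$, the smaller one in case of a tie. This is a function of finitely many $b_n$, and (\ref{shift}) gives $XN_s=(N_{s+l}-l)X$ for $X\in\M_l$. Pointwise, $s\mapsto N_s$ is nondecreasing and its jumps occur at least $m$ apart. Averaging over $0\leq s<m$, we find $s$ such that the projection $g=\{N_{s+k}=N_s\}$ has $\tau(I-g)\leq k/m=1/k$. With $N=N_s$ we get
$$[N,gX]=l\,gX\qquad(X\in\M_l,\ 0<l\leq k).$$

Let $\mathcal N$ be the fixed point algebra of the periodic flow $\operatorname{Ad}(e^{-itN})\circ\gamma_t$, and let $E_k$ be the average over this flow. On $\mathcal N$ we have $\gamma_t=\operatorname{Ad}(e^{itN})$. So $E_k(\A_0)=\A_0\cap\mathcal N$ is the block triangular part given by the spectral projections of $N$ in decreasing order. For $X\in\M_l$ and $0<l\leq k$ we have $gX\in\mathcal N$, whence $\|E_k(X)-X\|_2\leq k^{-1/2}\|X\|$. The $\M_l$ with $l>0$ span a dense subspace of $H^2_0$, which completes the proof.
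\end{proof}

We can now prove the main theorem.

\medskip
{\bf Theorem 5.3.} Let $\M$ be a finite, $\sigma$-finite von Neumann algebra. Let $\A$ be a type 1 subdiagonal algebra of $\M$, or more generally $\A=H^\infty(\gamma)$ for a periodic flow $\gamma$. The following are equivalent.

$(1)$ $\A^{-1}$ is connected.

$(2)$ $G(\A)$ is contractible.

$(3)$ $Z(\M)\subseteq\D$.

\begin{proof}
$(3)\Rightarrow(2)$. Let $z\in Z(\D)$ be the projection giving the type I part of $\D$. A partial isometry $U\in\M_n$ implements an isomorphism between two corners of $\D$, so $Uz=zU$. Hence $z\in Z(\M)$, and $\A=z\A\oplus(I-z)\A$. Both diagonals are irreducible by Lemma 5.1. Apply Lemma 5.2 and Proposition 4.4 to the first summand and Corollary 4.3 to the second.

$(2)\Rightarrow(1)$. This holds because $\D^{-1}$ is connected.

$(1)\Rightarrow(3)$. If $(3)$ fails, there is a nonzero central partial isometry $V\in\M_n$ with $n>0$. Passing to a direct summand, assume that $V$ is unitary. Its distribution under $\tau$ is Haar measure. Let $g$ map the unit disc conformally onto the strip $|\operatorname{Re}\zeta|<1$, with $g(0)=0$. Then $g(V)\in H_0^2$ is unbounded, while $A=e^{g}(V)\in\A^{-1}$.

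By $(1)$, $A=e^{X_1}\cdots e^{X_l}$ with $X_i\in\A$. The center-valued trace $T$ commutes with $\gamma$, so $Y=\sum T(X_i)\in\A$. Multiplicativity of the Fuglede--Kadison determinant \cite{fk} gives
$$\operatorname{Re}g(V)=T(\log|A|)=\operatorname{Re}Y .$$
So $g(V)-Y\in H^2\cap(H^2)^*=L^2(\D)$. Then $g(V)=Y-\Phi(Y)$ is bounded, a contradiction.
\end{proof}

Applying the theorem to all $M_n(\A)$ gives the following.

\medskip
{\bf Corollary 5.4.} Let $\A$ be a type 1 subdiagonal algebra in a finite factor. Then $\Phi:\A^{-1}\to\D^{-1}$ is a homotopy equivalence, every invertible element of $\A$ is a finite product of exponentials of elements of $\A$, $K_0(\A)\cong K_0(\D)$ and $K_1(\A)=0$.

\medskip
{\bf Example 5.5.} Let $\alpha$ be an automorphism of $\D$ preserving a faithful normal tracial state. The diagonal of $\D\rtimes_\alpha\mathbb Z_+$ is irreducible exactly when all nonzero powers of $\alpha$ are properly outer. By Lemma 5.1 and Theorem 5.3, this is exactly when the invertible group is connected. In particular, for an invertible measure preserving transformation of a standard probability space $Y$, the invertible group of $L^\infty(Y)\rtimes\mathbb Z_+$ is connected if and only if almost every orbit is infinite.
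\medskip

We do not know whether Theorem 5.3 holds for trace preserving flows that are not periodic, or what the right criterion is for type 1 subdiagonal algebras in general infinite von Neumann algebras.

\section{The invertible group of a nest algebra}

The subdiagonal algebras of $\mathcal B(\mathcal H)$ are nest algebras \cite{jos}. In this section $\mathcal L$ is any complete nest on a separable Hilbert space $\mathcal H$. Compression to the atoms $E$ of $\mathcal L$ is a homomorphism of $\Alg\mathcal L$ onto the von Neumann algebra $\D_a=\prod_E\mathcal B(E\mathcal H)$. On invertible groups it is split by extending with the identity. If $G(\mathcal L)$ is its kernel there, then $(\Alg\mathcal L)^{-1}$ is homeomorphic to $\D_a^{-1}\times G(\mathcal L)$ and retracts onto $G(\mathcal L)$.

Suppose first that no two atoms of finite rank are adjacent. We combine Kuiper's argument \cite{kui} with the idea in \cite{dop} of factoring through a part of infinite multiplicity. Let
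$$\mathfrak J=\{X\in\Alg\mathcal L:EXE=0\text{ for all atoms }E\text{ of finite rank}\}.$$
Using a faithful normal state, write $\mathcal L=\{N_t:t\in\Omega\}$ with $\Omega\subseteq[0,1]$ compact. The atoms correspond to the gaps of $\Omega$. Let $\mu$ be the sum of Lebesgue measure on the gaps of the infinite rank atoms and a finite diffuse measure whose support is the perfect kernel of $\Omega$. For $s<t$ in $\Omega$,
\begin{equation}\label{mu}
\mu((s,t))>0\iff N_t-N_s\text{ has infinite rank}.
\end{equation}
Indeed, if $(s,t)\cap\Omega$ is countable and nonempty, it has an isolated point, and one of the two atoms adjoining this point has infinite rank. The other cases are immediate.

Let $P_f$ be the sum of the finite rank atoms, and put
$$\mathcal K=(P_f^\perp\mathcal H\oplus L^2(\mu))\otimes\ell^2,\qquad K_t=(N_t\oplus\chi_{[0,t]})\otimes I .$$
An operator between two of the spaces $\mathcal H,\mathcal K$ is \emph{triangular} if for each $t\in\Omega$ it maps the subspace with index $t$ into the subspace with index $t$. Triangular operators on $\mathcal H$ that factor triangularly through $\mathcal K$ lie in $\mathfrak J$, since $K_t$ does not change across a finite rank atom.

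\medskip
{\bf Lemma 6.1.} Suppose that no two finite rank atoms of $\mathcal L$ are adjacent.

$(1)$ Every $X\in\mathfrak J$ is a product of triangular operators $\mathcal H\to\mathcal K\to\mathcal H$.

$(2)$ For any finite dimensional space $\mathcal F\subseteq\mathcal B(\mathcal H)$ there are triangular $V,W:\mathcal K\to\mathcal H$ and $V',W':\mathcal H\to\mathcal K$ with $V'V=W'W=I$, $V'W=W'V=0$ and $W'\mathcal FV=0$.

\begin{proof}
$(1)$ The operator $P_f^\perp X$ clearly factors, and $\mathcal K\cong\mathcal K\oplus\mathcal K$. So we need only factor $P_fX=\sum_iE_iX$, where $E_1,E_2,\dots$ are the finite rank atoms. Let $b_i$ be the right endpoint of the gap of $E_i$. Then $E_iXN_{b_i}=0$, and we may omit $E_i$ if $b_i=1$.

If $b_i$ is a limit from the right in $\Omega$, choose $1=t_{i0}>t_{i1}>\cdots$ in $\Omega$ decreasing to $b_i$, and put $X_{in}=E_iX(N_{t_{i,n-1}}-N_{t_{in}})$. As $E_i$ has finite rank, we can arrange that $\|X_{in}\|\leq4^{-i-n}$ for $n\geq2$. Put $\mathcal K_{in}=(K_{t_{in}}-K_{b_i})\mathcal K$. Otherwise $E_i$ is followed by an atom $F$ of infinite rank, and we use just one term, $X_{i1}=E_iX$, with $\mathcal K_{i1}=F\mathcal H\otimes\ell^2$.

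All $\mathcal K_{in}$ are infinite dimensional by (\ref{mu}). Choose partial isometries $U_{in}$ with initial projections $E_i$ and mutually orthogonal ranges in $\mathcal K_{in}$. Put $\lambda_{i1}=1$ and $\lambda_{in}=2^{-i-n}$ for $n\geq2$. Then
$$P_fX=\Big(\sum\lambda_{in}U_{in}^*\Big)\Big(\sum\lambda_{in}^{-1}U_{in}X_{in}\Big).$$
Each summand is triangular. Both sums are bounded, because the terms with $n\geq2$ converge absolutely and $\|\sum_iX_{i1}\|\leq\|X\|+1$.

$(2)$ Write $x\otimes y$ for the operator $h\mapsto\langle h,y\rangle x$. We claim that $I_{\mathcal K}=\sum_qx_q\otimes y_q$ for Bessel sequences $(x_q),(y_q)$ with the following property: for each $q$ there is an infinite dimensional $\mathcal H_q\subseteq\mathcal H$ such that $x_q\otimes h$ and $h\otimes y_q$ are triangular for all $h\in\mathcal H_q$.

On $F\mathcal H\otimes\ell^2$, for an infinite rank atom $F$, take an orthonormal basis and $\mathcal H_q=F\mathcal H$. On the remaining part $\mathcal K_c$ of $\mathcal K$, the formula for $K_t$ defines a strongly continuous family for all $t\in[0,1]$. Parametrize this continuous nest as a strictly increasing family $(Q_s)_{s\in[0,1]}$.

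Let $\Lambda=\mathbb Q\cap(0,1)$, and let $P_J$ be the projection on $\ell^2(\Lambda)$ given by an initial segment $J$. The map $P_J\mapsto P_J\oplus Q_{\sup J}$ is an order isomorphism of complete nests that preserves the ranks of all differences. By Davidson's similarity theorem \cite{dav}, every such isomorphism is implemented by an invertible operator $S$. Let $(\delta_q)$ be the standard basis of $\ell^2(\Lambda)$, and let $x_q,y_q$ be the components in $\mathcal K_c$ of $S\delta_q$ and $(S^{-1})^*\delta_q$. Then $\sum x_q\otimes y_q=I$ on $\mathcal K_c$, $Q_qx_q=x_q$ and $Q_qy_q=0$.

Replace $x_q,y_q$ by $Q_{s_q}x_q,Q_{t_q}^\perp y_q$, with $s_q<q<t_q$ so close that the sum of the norms of all the changes is small. The new sum $R=\sum x_q\otimes y_q$ is close to $I$ and leaves each $Q_s$ invariant. Replacing $x_q$ by $R^{-1}x_q$ restores the sum $I$. Now for each $q$ there are $s<t$ in $[0,1]$ with $K_sx_q=x_q$, $K_ty_q=0$ and $K_s\neq K_t$ on $\mathcal K_c$. Let $[s',t']\supseteq[s,t]$ be the smallest interval with endpoints in $\Omega$. Then $\mathcal H_q=(N_{t'}-N_{s'})\mathcal H$ has the required property, and it is infinite dimensional by (\ref{mu}). This proves the claim.

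Choose inductively an orthonormal system of vectors $f_q,g_q\in\mathcal H_q$ with $\langle Af_q,g_{q'}\rangle=0$ for all $q,q'$ and $A\in\mathcal F$. Each step imposes only finitely many linear conditions. Put $V=\sum f_q\otimes y_q$ and $V'=\sum x_q\otimes f_q$, and define $W,W'$ in the same way from the $g_q$.
\end{proof}

{\bf Proposition 6.2.} If no two finite rank atoms of $\mathcal L$ are adjacent, then $G(\mathcal L)$ is contractible.

\begin{proof}
$G(\mathcal L)$ is a retract of the group $\mathcal G$ of elements of $I+\mathfrak J$ that are invertible in $\Alg\mathcal L$. Let $x\mapsto A=A(x)$ be a continuous map $\partial\Delta\to\mathcal G$. We may assume that it is piecewise affine. Apply Lemma 6.1(2) to the span of its values.

Put $U=AV$ and $U'=V'A^{-1}(I-WW')$. Then $U'U=I$ and $U'W=W'U=0$. So
$$R_t=I+(\cos t-1)(UU'+WW')+\sin t\,(WU'-UW')$$
is a one-parameter group in $\mathcal G$, continuous in $x$, and $R_{\pi/2}AV=W$. After a second such rotation from $W$ to $V$, we may assume that $AV=V$. Let $e=VV'$. The homotopy $A-teA(I-e)$ reduces us to the case $A-I\in(I-e)\mathfrak J(I-e)$. We may again assume that $A$ is piecewise affine.

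Identify $\mathcal K$ with $\mathcal K\oplus\mathcal K\oplus\cdots$. Applying Lemma 6.1(1) to a basis of the span of the values of $A-I$, we write $A(x)-I=X_1X_2(x)$. Here the factors are triangular and pass through the first summand, and $X_2$ is continuous. Put $Y_1=(I-e)X_1V'$ and $Y_2=VX_2(I-e)$. Then $A=I+Y_1Y_2$, $Y_1^2=Y_2^2=0$, and
$$(I+Y_1)(I+Y_1Y_2)(I-Y_2)=(I-Y_2)(I+Y_2Y_1)(I+Y_1).$$
So $A$ is homotopic to $I+Y_2Y_1$. This is the image of a family $B\oplus I\oplus I\oplus\cdots$ under the homomorphism $C\mapsto I+V(C-I)V'$ from the invertible group of the triangular algebra on $\mathcal K$ into $\mathcal G$. By the usual $2\times2$ rotations, that family is homotopic to
$$B\oplus(B^{-1}\oplus B)\oplus\cdots=(B\oplus B^{-1})\oplus(B\oplus B^{-1})\oplus\cdots,$$
and hence to $I$.
\end{proof}

{\bf Theorem 6.3.} For every nest $\mathcal L$ on a separable Hilbert space, $G(\mathcal L)$ is contractible. Thus $(\Alg\mathcal L)^{-1}$ is homotopy equivalent to $\D_a^{-1}$.

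\begin{proof}
Let $I_k$ be the sums of the maximal runs of consecutive finite rank atoms. These are intervals of $\mathcal L$. Deleting the projections strictly inside them gives a nest $\mathcal L_1$ in which no two finite rank atoms are adjacent. The map $A\mapsto\sum I_kAI_k+(I-\sum I_k)$ is an idempotent endomorphism of $G(\mathcal L)$ with kernel $G(\mathcal L_1)$. If $G_2$ is its range, then $G(\mathcal L)$ is homeomorphic to $G(\mathcal L_1)\times G_2$. The first factor is contractible by Proposition 6.2.

Each $I_k\mathcal H$ has an orthonormal basis, indexed by an interval of $\mathbb Z$, that lists bases of the atoms in order. The elements of $G_2$ and their inverses are upper triangular with diagonal $I$ in these bases. Exhaust the $k$th index set by increasing finite intervals $J_{kn}$. Compression maps $G_2$ into $G(\mathfrak T)$, where $\mathfrak T=\prod_{k,n}\mathcal T_{|J_{kn}|}$ is of class (a).

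Conversely, the entrywise limit along a free ultrafilter in $n$ is contractive on $\mathfrak T$. It is multiplicative, because each entry of a product of triangular matrices is a sum over a fixed finite set. Followed by the retraction onto $G(\mathcal L)$, it gives a continuous map $G(\mathfrak T)\to G_2$ that is a left inverse of the compression. So $G_2$ is a retract of $G(\mathfrak T)$, which is contractible by Theorem 3.4.
\end{proof}

{\bf Example 6.4.} Let $\A$ be the algebra of triangular operators on $\ell^2(\mathbb N)$, the type 1 subdiagonal algebra of \cite[Example 2.8]{ji}. Then $\A^{-1}$ is homotopy equivalent to the unitary group of $\ell^\infty(\mathbb N)$. Hence $\pi_1(\A^{-1})$ is the group of bounded integer sequences, and all its other homotopy groups vanish.

\begin{thebibliography}{99}
\bibitem{arv} W. B. Arveson, Analyticity in operator algebras, Amer. J. Math. 89 (1967), 578--642.
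\bibitem{bla} B. Blackadar, $K$-Theory for Operator Algebras, 2nd ed., Cambridge Univ. Press, 1998.
\bibitem{bl1} D. P. Blecher and L. E. Labuschagne, Characterizations of noncommutative $H^\infty$, Integral Equations Operator Theory 56 (2006), 301--321.
\bibitem{bl2} D. P. Blecher and L. E. Labuschagne, A Beurling theorem for noncommutative $L^p$, J. Operator Theory 59 (2008), 29--51.
\bibitem{bou} J. Bourgain, New Banach space properties of the disc algebra and $H^\infty$, Acta Math. 152 (1984), 1--48.
\bibitem{dav} K. R. Davidson, Similarity and compact perturbations of nest algebras, J. Reine Angew. Math. 348 (1984), 72--87.
\bibitem{do} K. R. Davidson and J. L. Orr, The invertibles are connected in infinite multiplicity nest algebras, Bull. London Math. Soc. 27 (1995), 155--161.
\bibitem{dop} K. R. Davidson, J. L. Orr and D. R. Pitts, Connectedness of the invertibles in certain nest algebras, Canad. Math. Bull. 38 (1995), 412--420.
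\bibitem{exe} R. Exel, Maximal subdiagonal algebras, Amer. J. Math. 110 (1988), 775--782.
\bibitem{fh} T. Fack and P. de la Harpe, Sommes de commutateurs dans les alg\`ebres de von Neumann finies continues, Ann. Inst. Fourier 30 (1980), 49--73.
\bibitem{fk} B. Fuglede and R. V. Kadison, Determinant theory in finite factors, Ann. of Math. 55 (1952), 520--530.
\bibitem{hr} J. Hjelmborg and M. R\o rdam, On stability of $C^*$-algebras, J. Funct. Anal. 155 (1998), 153--170.
\bibitem{ji} G. Ji, Subdiagonal algebras with the Beurling type invariant subspaces, arXiv:1904.01746.
\bibitem{ji2} G. Ji, Maximality and finiteness of type 1 subdiagonal algebras, arXiv:2003.12966.
\bibitem{jos} G. Ji, T. Ohwada and K.-S. Saito, Certain structure of subdiagonal algebras, J. Operator Theory 39 (1998), 309--317.
\bibitem{kis} S. V. Kislyakov, Interpolation of $H^p$-spaces: some recent developments, Israel Math. Conf. Proc. 13 (1999), 102--140.
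\bibitem{kui} N. H. Kuiper, The homotopy type of the unitary group of Hilbert space, Topology 3 (1965), 19--30.
\bibitem{mss} A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem, Ann. of Math. 182 (2015), 327--350.
\bibitem{mw} M. Marsalli and G. West, Strong connectedness of the invertibles in a finite subdiagonal algebra, Proc. Amer. Math. Soc. 128 (2000), 2967--2972.
\bibitem{mms} M. McAsey, P. S. Muhly and K.-S. Saito, Nonselfadjoint crossed products (invariant subspaces and maximality), Trans. Amer. Math. Soc. 248 (1979), 381--409.
\bibitem{pal} R. S. Palais, Homotopy theory of infinite dimensional manifolds, Topology 5 (1966), 1--16.
\bibitem{pr} V. I. Paulsen and M. Raghupathi, Some new equivalences of Anderson's paving conjectures, arXiv:0706.2644.
\bibitem{pit} D. R. Pitts, A note on the connectedness problem for nest algebras, Proc. Amer. Math. Soc. 114 (1992), 181--183.
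\bibitem{pop} S. Popa, Independence properties in subalgebras of ultraproduct II$_1$ factors, J. Funct. Anal. 266 (2014), 5818--5846.
\bibitem{pv} S. Popa and S. Vaes, Paving over arbitrary MASAs in von Neumann algebras, Anal. PDE 8 (2015), 1001--1023.
\bibitem{ran} N. Randrianantoanina, Hilbert transform associated with finite maximal subdiagonal algebras, J. Austral. Math. Soc. Ser. A 65 (1998), 388--404.
\bibitem{sma} S. Smale, A Vietoris mapping theorem for homotopy, Proc. Amer. Math. Soc. 8 (1957), 604--610.
\bibitem{zy} M. Zhang and H. Yue, A note on the connectedness of the invertible group of a nest algebra, Commun. Math. Res. 30 (2014), 329--333.
\end{thebibliography}
\end{document}
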